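\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{conclusion}[proposition]{Conclusion}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\bH{{\mathbb H}}
\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\dA{{\mathscr A}}
\def\dB{{\mathscr B}}
\def\dE{{\mathscr E}}
\def\dT{{\mathscr T}}
\def\fX{{\mathfrak X}}
\def\fH{{\mathfrak H}}
\def\lto{\longrightarrow}
\def\prf{\operatorname{perf}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Ker{\operatorname{Ker}}
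\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}
\def\Per{\operatorname{Per}}
\def\HP{\operatorname{HP}}
\def\HC{\operatorname{HC}}

\title[The Schottky problem for noncommutative curves]{Secant lines, nodal threefolds, and the Schottky problem for noncommutative curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Noncommutative algebraic geometry, differential graded categories, Krull--Schmidt partners, intermediate Jacobians, conifold transitions}

\begin{document}

\begin{abstract}
For any smooth projective complex curve we construct a smooth and proper DG category that differs from its derived category by exceptional objects, and whose deformations realize all formal deformations of the principally polarized Jacobian. Thus the periods of noncommutative curves satisfy no Schottky relations. The deformations come from a family of compact complex threefolds with submersive period map. As a consequence, every complex abelian variety is isogenous to the intermediate Jacobian of a compact complex threefold.
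\end{abstract}

\maketitle

\section*{Introduction}

The derived category of a curve can be changed without changing its K-theory. One glues some exceptional objects to it and then passes to the orthogonal of a different exceptional collection. Categories obtained in this way were introduced by D.~Orlov under the name of Krull--Schmidt partners \cite{Or16}. In \cite{Or24} he showed that they give minimal noncommutative resolutions of nodal curves, and he proposed to regard his examples as smooth proper noncommutative curves. It is natural to ask how much larger the class of such objects is than the class of ordinary curves.

Several theorems say that there is nothing new if the notion of a curve is understood homologically. Saturated noetherian hereditary categories come from quivers and from orbifold curves \cite{RV}, and there is a similar result for categories with a stability condition of small global dimension \cite{Su}. In this paper we look at the question from the side of deformation theory. We call two smooth proper categories {\sf stably equivalent} if they become equivalent after gluing exceptional objects (Definition \ref{stable}), and by a {\sf noncommutative curve} we mean a category that is stably equivalent to the category of perfect complexes $\prf C$ on a smooth projective curve $C.$

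Exceptional objects do not contribute to odd cyclic homology. Therefore a noncommutative curve has the same Jacobian $J(C)$ as the curve $C,$ and its deformations have periods in the Siegel space $\fH_g.$ For $g\ge 2$ the periods of ordinary curves depend on $3g-3$ parameters, whereas $\dim\fH_g=g(g+1)/2.$ The Schottky problem asks for the relations between them. A semiorthogonal decomposition survives under deformation, so gluing alone cannot remove these relations. Taking orthogonals does create new deformations. This phenomenon was found by A.~Kuznetsov and E.~Shinder for nodal varieties \cite{KS}, and it was studied for curves by V.~Alexeev and A.~Kuznetsov \cite{AK}. In the examples known to us the resulting abelian varieties belong to special families, such as Jacobians, Prym varieties, and intermediate Jacobians of Fano threefolds.

We prove that no relation survives. For every curve $C$ of genus $g\ge1$ there is a noncommutative curve $\dB,$ stably equivalent to $\prf C,$ such that every deformation of the principally polarized abelian variety $J(C)$ over an Artinian ring is induced by a smooth and proper deformation of $\dB$ (Theorem \ref{main}). These deformations form one formal family whose period map is an isomorphism onto the formal neighbourhood of $J(C)$ in $\fH_g.$

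The construction is geometric. We embed $C$ in $\PP^3,$ take $g(g+1)/2$ general secant lines, and blow up the curve together with one point on each line. The lines can then be contracted to nodes of an algebraic space $X_0,$ and $\dB$ is the part of $\prf X_0$ that remains after the nodes are absorbed in the sense of \cite{KS}. The nodes can be smoothed independently, and this does not change the third cohomology. We show that smoothing the node of the secant through $v,w\in C$ moves the periods in the direction
\[
(\omega,\omega')\longmapsto \omega(v)\omega'(w)+\omega(w)\omega'(v),\qquad \omega,\omega'\in H^0(C,K_C),
\]
up to a direction tangent to the Jacobian locus (Proposition \ref{variation}). These directions span the tangent space of $\fH_g.$ This also gives a result in complex geometry. Every principally polarized abelian variety in a nonempty open subset of the moduli space is the intermediate Jacobian of a compact complex threefold, and up to isogeny every complex abelian variety occurs (Theorem \ref{submersion} and Corollary \ref{isogeny}).

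The idea of contracting rational curves and smoothing the nodes outside the class of K\"ahler manifolds is due to H.~Clemens and R.~Friedman \cite{Cl,Fr}. For a single node, the direction above is the one in which the Prym locus leaves the Jacobian locus at a Wirtinger cover (see \cite{DS}), and our calculation follows the plumbing method of J.~Fay \cite{Fa}. The new point is that arbitrarily many such directions can be integrated simultaneously.

One natural question is not settled here. Our family of categories is formal, and our family of threefolds is analytic. We do not prove that a general abelian variety is the Jacobian of a smooth and proper DG algebra over $\CC$ (see Remark \ref{limits}).

\section{Preliminaries}

\subsection{Stable equivalence and deformations}

We work over $\CC.$ All DG categories are pretriangulated and idempotent complete, and $\prf X$ is the DG category of perfect complexes on an algebraic space $X.$ A DG category over a commutative ring $R$ is {\sf smooth and proper} if it is the category of perfect modules over a DG $R$-algebra that is perfect both as a bimodule and as a complex of $R$-modules. By an Artinian ring we always mean a local Artinian $\CC$-algebra with residue field $\CC.$

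\begin{definition}\label{stable}
Smooth and proper DG categories $\dA$ and $\dB$ are {\sf stably equivalent} if both can be embedded as admissible subcategories into one smooth and proper DG category $\dT$ so that both orthogonals have full exceptional collections.
\end{definition}

This is a variant of the relation introduced in \cite{Or16}; we do not require the two orthogonals to be equivalent. By additivity, a stable equivalence identifies the Hochschild homology of $\dA$ and $\dB$ in all nonzero degrees. It also gives isomorphisms of periodic cyclic homology
\[
\HP_{-1}(\dA)\cong\HP_{-1}(\dT)\cong\HP_{-1}(\dB).
\]

\begin{definition}
A {\sf deformation} of $\dB$ over an Artinian ring $R$ is a smooth and proper DG category $\dB_R$ over $R$ with an equivalence $\dB_R\otimes_R\CC\cong\dB.$ It is called {\sf geometric} if $\dB_R$ is an $R$-linear semiorthogonal component of $\prf\cX$ for an algebraic space $\cX$ that is flat and proper over $R.$
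\end{definition}

We will use Artin's theorem \cite[Th.~7.3]{Ar}: analytification is an equivalence between proper algebraic spaces over $\CC$ and compact complex spaces whose reduction is Moishezon. We do not distinguish between the two.

\subsection{Periods}

Let $\cX$ be flat and proper over an Artinian ring $R,$ with closed fibre $X_0.$ Denote by $\mathbf L\Omega^{\le p}_{\cX/R}$ the quotient of the derived de Rham complex by the $(p+1)$-st term of the Hodge filtration. There are functorial decompositions
\begin{equation}\label{cyclic}
\HP_{-1}(\cX/\CC)=\bigoplus_p H^{2p+1}(X_0,\CC),\qquad
\HC_{-1}(\cX/R)=\bigoplus_p \bH^{2p+1}(\cX,\mathbf L\Omega^{\le p}_{\cX/R}).
\end{equation}
The canonical map from the first group to the second is induced on each summand by the map $\CC\to\mathbf L\Omega^{\le p}_{\cX/R}$ in the analytic topology. For schemes this is the comparison of cyclic homology with derived de Rham and Betti cohomology \cite{FT,Bh,An}. It extends to algebraic spaces by descent.

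In particular, restriction to $X_0$ is an isomorphism on $\HP_{-1}.$ The same is then true for each semiorthogonal component. Thus for a geometric deformation $\dB_R$ we obtain an $R$-linear map
\[
\HP_{-1}(\dB)\otimes R\cong\HP_{-1}(\dB_R/\CC)\otimes R\lto\HC_{-1}(\dB_R/R).
\]

\begin{definition}
The kernel $F(\dB_R)\subset\HP_{-1}(\dB)\otimes R$ of this map is called the {\sf period} of $\dB_R.$
\end{definition}

It depends only on the DG category $\dB_R,$ and it is the Hodge filtration written in the Gauss--Manin trivialization. For a deformation $\cC$ of a curve $C$ we have
\[
F(\prf\cC)=H^0(\cC,\Omega^1_{\cC/R})\subset H^1(C,\CC)\otimes R.
\]

From now on $C$ is a smooth connected projective curve of genus $g\ge1.$ We regard the Siegel space $\fH_g$ as the open set of positive subspaces in the Lagrangian Grassmannian of $H^1(C,\CC).$ It has the marked point $F_0=H^0(C,K_C).$ Deformations of the principally polarized Jacobian $J(C)$ over $R$ correspond to $R$-points of $\fH_g$ centred at $F_0,$ i.e.\ to Lagrangian direct summands $F\subset H^1(C,\CC)\otimes R$ that lift $F_0.$

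Let $D=\CC[\varepsilon]/(\varepsilon^2).$ If $F$ is a point over $D,$ then any $\omega\in F_0$ has a lift $\omega+\varepsilon\psi\in F,$ and we put
\[
Q_F(\omega,\omega')=\int_C\psi\wedge\omega',\qquad \omega'\in F_0.
\]
This identifies the tangent space of $\fH_g$ at $F_0$ with the space of symmetric bilinear forms on $F_0.$ Let $Q_\nu$ be the form given by the deformation of $C$ with class $\nu\in H^1(C,T_C).$ It is classical that, up to a nonzero constant,
\begin{equation}\label{torelli}
Q_\nu(\omega,\omega')=\langle\nu,\,\omega\omega'\rangle,
\end{equation}
where the bracket is the Serre pairing with $H^0(C,K_C^2).$

\section{Secant lines and nodal threefolds}

\subsection{The construction}

Embed $C$ into $\PP^3$ as a nondegenerate curve with $H^1(C,\cO_C(1))=0.$ Put $N=g(g+1)/2.$ We consider elements $q\in\Sym^2F_0$ as symmetric sections of $K_C\boxtimes K_C$ on $C\times C.$

\begin{lemma}\label{choice}
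There are pairs of distinct points $(v_j,w_j),\ j=1,\dots,N,$ on $C$ such that
\begin{itemize}
\item[(1)] the line $\overline{v_jw_j}$ meets $C$ only at $v_j$ and $w_j,$ and the tangent lines to $C$ at these points are skew;
\item[(2)] the lines $\overline{v_jw_j}$ are pairwise disjoint;
\item[(3)] if $q\in\Sym^2F_0$ vanishes at all the points $(v_j,w_j),$ then $q=0.$
\end{itemize}
\end{lemma}
\begin{proof}
Property (1) holds for a general pair \cite[IV.3]{Ha}. A general secant does not meet a given line, because the projection of $C$ from that line is nonconstant. Finally, a nonzero $q$ does not vanish at a general pair. So we can choose the pairs one after another, each time cutting down the space of vanishing sections $q$ by one dimension.
\end{proof}

Choose a point $p_j\notin C$ on each line $\overline{v_jw_j}.$ Let $\sigma:X\to\PP^3$ be the blow-up of $C$ and of all the points $p_j.$ Denote by $P_j\cong\PP^2$ the exceptional divisor over $p_j,$ and by $\ell_j\subset X$ the strict transform of the $j$-th line. The curve $\ell_j$ meets $P_j$ transversally at one point, and the sets $P_j\cup\ell_j$ are pairwise disjoint.

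Let $i:E\to X$ be the exceptional divisor over $C,$ and let $r:E\to C$ be the projection. The map
\begin{equation}\label{kappa}
\kappa=r_*i^*:H^3(X,\ZZ)\lto H^1(C,\ZZ)
\end{equation}
is an isomorphism with inverse $-i_*r^*.$ It identifies $H^{2,1}(X)$ with $F_0$ and the intermediate Jacobian of $X$ with $J(C).$

We will need the following description of $X$ near $\ell=\ell_j.$ We drop the index $j.$ Projection from $p$ makes the blow-up of $\PP^3$ at $p$ a $\PP^1$-bundle over $\PP^2,$ and the secant is one of its fibres. By Lemma \ref{choice}(1), the branches of $C$ at $v$ and $w$ map isomorphically onto two transversal curves. Hence there is a small bidisc $\Delta\subset\PP^2$ with coordinates $x,y,$ and a trivialization of the bundle with fibre coordinates $(z_0:z_1),$ in which these branches are
\[
C_v=\{y=z_0=0\},\qquad C_w=\{x=z_1=0\}.
\]
Thus $x$ and $y$ are local coordinates on $C$ at $v$ and $w.$ We use them to evaluate differentials at these points. The preimage $\widetilde Y\subset X$ of $\Delta$ is the blow-up of $C_v\sqcup C_w$ in $\Delta\times\PP^1.$ The formula $(\alpha:\beta:\gamma)=(xz_0^2:yz_1^2:z_0z_1)$ defines a morphism from $\widetilde Y$ to
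\begin{equation}\label{local}
Y=\{\alpha\beta=xy\gamma^2\}\subset\Delta\times\PP^2.
\end{equation}
It contracts $\ell$ to the unique node of $Y$ and is an isomorphism elsewhere. The fibres of $E$ over $C_v$ go to the lines $\alpha=0$ over the $x$-axis. The fibres of $E$ over $C_w$ go to the lines $\beta=0$ over the $y$-axis.

Replacing $\widetilde Y$ by $Y$ for every $j,$ we obtain a small contraction
\[
\pi:X\lto X_0
\]
onto a compact Moishezon threefold with $N$ nodes. In particular, each $\ell_j$ has normal bundle $\cO(-1)^2,$ and $\mathbf R\pi_*\cO_X=\cO_{X_0}.$

\subsection{Cohomology and deformations}

\begin{lemma}\label{cohom}
The threefold $X_0$ has the following properties.
\begin{itemize}
\item[(1)] $H^1(X_0,\ZZ)=H^5(X_0,\ZZ)=0,$ and $\pi^*:H^3(X_0,\ZZ)\to H^3(X,\ZZ)$ is an isomorphism.
\item[(2)] $H^q(X_0,\cO)=0$ for $q>0,$ and $H^0(X_0,\Omega^1)=H^3(X_0,\Omega^1)=0.$
\item[(3)] $H^1(X_0,\Omega^1)\cong H^2(X_0,\CC)$ and $H^2(X_0,\Omega^1)\cong H^2(X,\Omega^1).$
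\end{itemize}
\end{lemma}
\begin{proof}
Since $P_j\cdot\ell_k=\delta_{jk},$ the restriction map $H^2(X,\ZZ)\to\bigoplus_jH^2(\ell_j,\ZZ)$ is surjective. By the Leray spectral sequence, $H^2(X_0,\ZZ)$ is its kernel and $\pi^*$ is an isomorphism in all other degrees. This proves (1). The assertion about $\cO$ follows from $\mathbf R\pi_*\cO_X=\cO_{X_0}.$

The sheaf $\Omega^1_{X_0}$ has projective dimension one at the nodes. Hence it is reflexive and coincides with $\pi_*\Omega^1_X.$ We have $\Omega^1_X|_{\ell_j}=\cO(-2)\oplus\cO(1)^2,$ and the conormal bundle of $\ell_j$ is $\cO(1)^2.$ So the theorem on formal functions gives $R^1\pi_*\Omega^1_X=\bigoplus_jH^1(\ell_j,\Omega^1_{\ell_j}).$ The space $H^1(X,\Omega^1)=H^2(X,\CC)$ maps onto this sum. The remaining assertions again follow from the Leray spectral sequence.
\end{proof}

\begin{proposition}\label{unobstructed}
The Kuranishi space of $X_0$ is smooth. The restriction of any deformation of $X_0$ over $D$ to the $j$-th open set {\rm(\ref{local})} is isomorphic to
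\begin{equation}\label{localdef}
\alpha\beta=(xy-\lambda_j\varepsilon)\gamma^2
\end{equation}
for a unique $\lambda_j\in\CC,$ and every collection $(\lambda_1,\dots,\lambda_N)$ occurs.
\end{proposition}
\begin{proof}
Recall that for the blow-up $\sigma:\widetilde M\to M$ of a submanifold $Z$ the higher direct images of $T_{\widetilde M}$ vanish, and there is an exact sequence
\begin{equation}\label{blowup}
0\lto\sigma_*T_{\widetilde M}\lto T_M\lto N_{Z/M}\lto0.
\end{equation}
The normal bundle of $C$ is a quotient of $\cO_C(1)^4,$ so it has no first cohomology. Therefore $H^2(X,T_X)=0.$

Since $\pi$ is small, $\pi_*T_X=T_{X_0}.$ Since $T_X|_{\ell_j}=\cO(2)\oplus\cO(-1)^2,$ the theorem on formal functions gives $R^1\pi_*T_X=0.$ Thus $H^2(X_0,T_{X_0})=0.$ The singularities of $X_0$ are isolated hypersurface singularities. The local-to-global spectral sequence now shows that $\Ext^2(\Omega^1_{X_0},\cO)=0$ and that $\Ext^1(\Omega^1_{X_0},\cO)$ maps onto $H^0(\mathcal Ext^1(\Omega^1_{X_0},\cO))=\CC^N.$

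The family (\ref{localdef}) represents the element $\lambda_j$ of the $j$-th summand of $\CC^N.$ It remains to check that $H^1(Y,T_Y)=H^1(\widetilde Y,T_{\widetilde Y})$ is zero. By (\ref{blowup}) we have to extend the normal fields along $C_v\sqcup C_w$ to $\Delta\times\PP^1.$ Put $z=z_0/z_1.$ The fields $a(x)\partial_y+b(x)\partial_z$ give all normal fields along $C_v$ and are tangent to $C_w.$ The case of $C_w$ is symmetric.
\end{proof}

\section{Periods of the nodal threefolds}

\subsection{The period map}

We identify $H^3(X_0,\ZZ)$ with $H^1(C,\ZZ)$ by means of $\kappa\pi^*.$ Let $f:\fX\to S$ be the Kuranishi family of $X_0.$ We take for $S$ a small ball, so that $\fX$ has the same cohomology as $X_0.$ By Proposition \ref{unobstructed}, the fibres $X_t$ are smooth for $t$ in a dense open subset $S^{\circ}\subset S.$

Consider the two-term complex $\Omega^{\le1}_{\fX/S}=[\cO_{\fX}\to\Omega^1_{\fX/S}].$ By Lemma \ref{cohom}(2), we have $R^qf_*\Omega^{\le1}_{\fX/S}=R^{q-1}f_*\Omega^1_{\fX/S}$ for $q\ge2.$ Thus the inclusion of constants gives maps
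\[
\rho^q:H^q(X_0,\CC)\otimes\cO_S\lto R^{q-1}f_*\Omega^1_{\fX/S},\qquad q=2,3.
\]
The sheaf $\Omega^1_{\fX/S}$ is flat over $S,$ because the fibres are reduced local complete intersections. On $X_0$ it has cohomology only in degrees $1$ and $2,$ and all classes of degree $1$ extend by means of $\rho^2.$ Hence, after shrinking $S,$ the sheaf $R^2f_*\Omega^1_{\fX/S}$ is locally free of rank $g$ and commutes with base change. By Lemma \ref{cohom}, the map $\rho^3$ is surjective at the origin, with kernel $F_0.$ Shrinking $S$ again, we obtain a subbundle
\[
F=\Ker\rho^3\subset H^1(C,\CC)\otimes\cO_S
\]
of rank $g.$ For a deformation $\cX$ of $X_0$ over an Artinian ring $R,$ its pullback is
\begin{equation}\label{FX}
F(\cX)=\Ker\bigl(H^3(X_0,\CC)\otimes R\lto\bH^3(\cX,\Omega^{\le1}_{\cX/R})\bigr).
\end{equation}

For a compact complex threefold $M$ denote by $F^2H^3(M,\CC)$ the image of $\bH^3(M,\Omega^{\ge2}_M).$ The {\sf intermediate Jacobian} of $M$ is the quotient of $H^3(M,\CC)$ by $F^2H^3(M,\CC)+H^3(M,\ZZ).$

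\begin{proposition}\label{periodmap}
After shrinking $S,$ the subbundle $F$ defines a holomorphic map $\Per:S\to\fH_g.$ For $t\in S^{\circ}$ the intermediate Jacobian of $X_t,$ with the form given by the cup product, is the principally polarized abelian variety with period $\Per(t).$
\end{proposition}
\begin{proof}
Let $t\in S^{\circ}.$ The Milnor fibre $M_j\subset X_t$ of the $j$-th node is diffeomorphic to $S^3\times B^3,$ and there is an exact sequence
\[
0\lto H^3(X_0,\ZZ)\lto H^3(X_t,\ZZ)\lto\bigoplus_jH^3(M_j,\ZZ).
\]
The complement of the Milnor fibres in $X_t$ is diffeomorphic to the complement of tubular neighbourhoods of the curves $\ell_j$ in $X.$ In this complement the plane $P_j$ gives a $4$-chain. Since $P_j\cdot\ell_j=1,$ the boundary of the chain generates $H_3(\partial M_j,\ZZ)\cong H_3(M_j,\ZZ).$ So the vanishing cycles are homologous to zero in $X_t,$ and $H^3(X_0,\ZZ)\cong H^3(X_t,\ZZ).$ This isomorphism respects cup products.

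By construction $F_t=F^2H^3(X_t,\CC).$ This subspace is isotropic, since $\Omega^{\ge4}_{X_t}=0.$ By density, $F_t$ is Lagrangian for all $t\in S.$ Positivity is an open condition, and it holds at $t=0.$
\end{proof}

\subsection{A variational formula}

We compute the differential of $\Per$ by integrating over families of lines. In this subsection everything is analytic, and $\cX$ is a deformation of $X_0$ over $D.$

Let $a\in F(\cX).$ By (\ref{FX}), the image of $a$ in $\bH^3(\cX,\Omega^{\bullet}_{\cX/D})$ lifts to $\bH^3(\cX,\Omega^{\ge2}_{\cX/D}).$ We fix a lift and denote by $a'\in H^1(\cX,\Omega^2_{\cX/D})$ its leading term.

Suppose that $\cZ$ is a complex space over $D,$ that $s:\cS\to\cZ$ is a $\PP^1$-bundle, and that $h:\cS\to\cX$ is a morphism over $D.$ The trace along the fibres identifies $R^1s_*\Omega^2_{\cS/D}$ with $\Omega^1_{\cZ/D}.$ Hence $h^*a'$ defines a form
\[
\eta_{\cZ}\in H^0(\cZ,\Omega^1_{\cZ/D}).
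\]
These forms are compatible with pullbacks along maps $\cZ'\to\cZ.$ If $\cZ$ is a smooth curve over $D,$ not necessarily compact, then
\begin{equation}\label{class}
[\eta_{\cZ}]=s_*h^*a\quad\text{in}\quad H^1(\cZ,\CC)\otimes D.
\end{equation}
Indeed, integration along the fibres is a map of de Rham complexes that lowers the Hodge filtration by one.

\begin{lemma}\label{equising}
For every $\nu\in H^1(C,T_C)$ there is a deformation $\cX$ with $Q_{F(\cX)}=Q_\nu.$
\end{lemma}
\begin{proof}
Since $H^1(C,T_{\PP^3}|_C)=0,$ the class $\nu$ is represented by an embedded deformation $\cC\subset\PP^3_D.$ Blowing up $\cC$ and the points $p_j,$ we obtain a deformation $\widetilde{\cX}$ of $X.$ Since $R^1\pi_*\cO_X=0,$ the sheaf $\pi_*\cO_{\widetilde{\cX}}$ defines a deformation $\cX$ of $X_0$ with a morphism $\widetilde{\cX}\to\cX.$ Apply (\ref{class}) to the exceptional divisor over $\cC.$ We see that $F(\cX)\subseteq H^0(\cC,\Omega^1_{\cC/D}).$ Both modules are free of rank $g,$ so they coincide.
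\end{proof}

\begin{proposition}\label{variation}
Let $\cX$ be a deformation of $X_0$ over $D$ with parameters $\lambda_1,\dots,\lambda_N$ as in {\rm(\ref{localdef})}. Then there is a class $\nu\in H^1(C,T_C)$ such that
\[
Q_{F(\cX)}(\omega,\omega')=Q_\nu(\omega,\omega')+c\sum_{j=1}^N\lambda_j\bigl(\omega(v_j)\omega'(w_j)+\omega(w_j)\omega'(v_j)\bigr)
\]
for all $\omega,\omega'\in F_0,$ where $c$ is a universal nonzero constant.
\end{proposition}
\begin{proof}
First we construct $\nu.$ Let $C^{\circ}\subset C$ be the complement of all the points $v_j,w_j.$ The fibres of $E$ over $C^{\circ}$ lie in the smooth locus of $X_0$ and have normal bundle $\cO\oplus\cO(-1).$ Therefore the relative Douady space of $\cX$ is smooth over $D$ of relative dimension one at the corresponding points, and $C^{\circ}$ is an open subset of its closed fibre. This gives a deformation $\cC^{\circ}$ of $C^{\circ}$ that carries a family of lines in $\cX.$

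Near the $j$-th node we use the model (\ref{localdef}) and drop the index $j.$ Over the curve
\[
\cN=\{xy=\lambda\varepsilon\}\subset\Delta\times\Spec D
\]
there are two families of lines, $\alpha=0$ and $\beta=0.$ The first family identifies the part $x\ne0$ of $\cN$ with the part of $\cC^{\circ}$ near $v,$ and the function $x$ trivializes it over $D.$ The second family does the same for the part $y\ne0,$ the point $w$ and the function $y.$ Using these trivializations, we fill in all the punctures of $\cC^{\circ}.$ We obtain a deformation $\cC$ of the compact curve $C.$ Let $\nu$ be its class.

Now take $\omega\in F_0$ and a lift $a=\omega+\varepsilon\psi\in F(\cX).$ Put $\eta=\eta_{\cC^{\circ}}.$ Modulo $\varepsilon,$ the pullback of $a'$ to $X$ is the class $-i_*r^*\omega\in H^1(X,\Omega^2_X).$ Hence $\eta\equiv\omega$ modulo $\varepsilon.$ Let us find the polar part of $\eta$ at $v.$

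The family $\alpha=0$ gives a form
\[
\eta_{\cN}=A\,dx+B\,dy,
\]
where $A$ and $B$ are holomorphic near the origin of $\Delta,$ with values in $D.$ It coincides with $\eta$ for $x\ne0.$ Consider the restriction of the same family to the punctured $y$-axis $\{x=\varepsilon=0,\ y\ne0\}.$ Its lines sweep out an open part of the strict transform of the surface $\{x=0\}\times\PP^1.$ This part meets $E$ transversally along a section, which $r$ identifies with $C_w\setminus\{w\}.$ The Gysin map commutes with transversal pullback. So the restriction of $\eta_{\cN}$ to the $y$-axis is $-\omega|_{C_w},$ and therefore
\[
B(0,0)\equiv-\omega(w)\pmod{\varepsilon}.
\]
For $x\ne0$ we substitute $y=\lambda\varepsilon/x$ and $dy=-\lambda\varepsilon\,dx/x^2.$ This gives
\[
\eta=\varepsilon\Bigl(\frac{\lambda\,\omega(w)}{x^2}+\frac{b}{x}\Bigr)dx+(\text{a form holomorphic at }x=0)
\]
with some $b\in\CC.$ By (\ref{class}), the class of $\eta$ is the restriction of $a\in H^1(C,\CC)\otimes D$ to $C^{\circ}.$ Hence $\eta$ has no residues, and $b=0.$ By symmetry, the polar part of $\eta$ at $w$ is $\varepsilon\lambda\,\omega(v)\,dy/y^2.$

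Let $\widetilde\omega\in H^0(\cC,\Omega^1_{\cC/D})$ be an extension of $\omega.$ Then $\eta-\widetilde\omega=\varepsilon\zeta,$ where $\zeta$ is a differential of the second kind on $C.$ Its polar parts are $\lambda_j\omega(w_j)\,dx/x^2$ at $v_j$ and $\lambda_j\omega(v_j)\,dy/y^2$ at $w_j.$ Since $H^1(C,\CC)$ injects into $H^1(C^{\circ},\CC),$ we have $a=[\widetilde\omega]+\varepsilon[\zeta].$ Thus
\[
Q_{F(\cX)}(\omega,\omega')=Q_\nu(\omega,\omega')+\int_C[\zeta]\wedge\omega'.
\]
By the bilinear relations for differentials of the first and the second kind, the last term is $\pm2\pi\sqrt{-1}$ times the sum of the residues of $\zeta\int\!\omega'.$ This sum is equal to $\sum_j\lambda_j(\omega(w_j)\omega'(v_j)+\omega(v_j)\omega'(w_j)).$
\end{proof}

\subsection{Intermediate Jacobians of complex threefolds}

\begin{theorem}\label{submersion}
The period map $\Per:S\to\fH_g$ is a submersion at the origin.
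\end{theorem}
\begin{proof}
The cotangent space of $\fH_g$ at $F_0$ is $\Sym^2F_0.$ Let $q\in\Sym^2F_0$ annihilate the image of the differential. By Lemma \ref{equising}, it annihilates all the forms $Q_\nu.$ By Propositions \ref{unobstructed} and \ref{variation}, we then have $\sum_j\lambda_j\,q(v_j,w_j)=0$ for all $\lambda_1,\dots,\lambda_N.$ Lemma \ref{choice}(3) implies that $q=0.$
\end{proof}

\begin{corollary}\label{isogeny}
The principally polarized abelian varieties of dimension $g$ that are intermediate Jacobians of compact complex threefolds contain an analytically open subset of the moduli space whose closure contains all Jacobians. Every complex abelian variety is isogenous to the intermediate Jacobian of a compact complex threefold.
\end{corollary}
\begin{proof}
Shrink $S$ so that $\Per$ is a submersion everywhere. Then $\Per(S^{\circ})$ is open, and $F_0$ lies in its closure. As $C$ is arbitrary, the first assertion follows from Proposition \ref{periodmap}.

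Any abelian variety of dimension $g$ is isogenous to a principally polarized one, with some period $\tau\in\fH_g.$ The group $\mathrm{Sp}_{2g}(\mathbb Q)$ is dense in $\mathrm{Sp}_{2g}(\mathbb R),$ which acts transitively on $\fH_g.$ Hence the $\mathrm{Sp}_{2g}(\mathbb Q)$-orbit of $\tau$ meets $\Per(S^{\circ}).$ All points of this orbit give isogenous abelian varieties.
\end{proof}

\section{Noncommutative curves and their deformations}

\subsection{A category stably equivalent to the curve}

By the blow-up formula \cite{Or92}, the category $\prf X$ has a semiorthogonal decomposition that consists of $\prf C$ and $2N+4$ exceptional objects. We now describe another exceptional collection in it. This is an instance of the absorption of nodes from \cite{KS}. We give the proofs, since $X_0$ is only an algebraic space.

Put $K_j=\cO_{\ell_j}(-1)$ and $L_j=\cO_{P_j}.$ The sheaf $K_j$ is a $3$-spherical object, and $L_j$ is exceptional. Since $\ell_j$ and $P_j$ meet transversally at one point, the space $\Ext^*(K_j,L_j)$ is one-dimensional and lies in degree $2.$ Define $L'_j$ by the exact triangle
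\[
K_j[-2]\lto L_j\lto L'_j.
\]
The object $L'_j$ is the image of $L_j$ under the spherical twist along $K_j,$ which is an autoequivalence \cite{ST}. So $L'_j$ is exceptional. The triangle shows that $\Ext^*(L'_j,L_j)=0.$ The pairs $(L_j,L'_j)$ have disjoint supports for different $j,$ so together they form an exceptional collection.

\begin{definition}
Denote by $\dB\subset\prf X$ the left orthogonal to the collection $(L_1,L'_1,\dots,L_N,L'_N).$
\end{definition}

The category $\dB$ is smooth and proper, and it is stably equivalent to $\prf C.$ The resulting identification $\HP_{-1}(\dB)\cong H^3(X,\CC)\cong H^1(C,\CC)$ agrees with (\ref{kappa}) up to a nonzero scalar, which does not affect periods.

\begin{proposition}\label{descent}
The category $\dB$ lies in the image of the fully faithful functor $\mathbf L\pi^*:\prf X_0\to\prf X.$ It is an admissible subcategory of $\prf X_0,$ and the map $\HP_{-1}(\dB)\to\HP_{-1}(X_0)$ is an isomorphism.
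\end{proposition}
\begin{proof}
Let $G\in\dB.$ Then $\Ext^*(G,K_j)=0$ for all $j.$ We have to show that $\mathbf R\pi_*G$ is perfect and that $\mathbf L\pi^*\mathbf R\pi_*G\to G$ is an isomorphism. This can be checked over the completed local ring of each node. Over this ring the small resolution has the tilting bundle $\cO\oplus\cO(1)$ \cite{VdB}, and its endomorphism algebra is semiperfect. Hence $G$ is represented by a bounded minimal complex whose terms are sums of copies of $\cO$ and $\cO(1).$ The object $K_j[1]$ corresponds to the simple module attached to $\cO(1).$ So the vanishing of $\Ext^*(G,K_j)$ means that $\cO(1)$ does not occur, and $G$ is the pullback of a finite free complex.

A smooth and proper subcategory of a proper category is admissible \cite{BK}. Finally, in the sequence
\[
\HP_{-1}(\dB)\lto\HP_{-1}(X_0)\lto\HP_{-1}(X)
\]
the composition is an isomorphism by additivity. The second map is an isomorphism by (\ref{cyclic}) and Lemma \ref{cohom}(1).
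\end{proof}

\subsection{Deformations and their periods}

Let $\cX$ be a deformation of $X_0$ over an Artinian ring $R.$ By Artin's theorem it is an algebraic space. Denote by $\dB_{\cX}\subset\prf\cX$ the full subcategory of objects whose derived restriction to $X_0$ lies in $\dB.$

\begin{proposition}\label{lifting}
The category $\dB_{\cX}$ is a geometric deformation of $\dB.$ Its formation commutes with change of the ring $R,$ and $F(\dB_{\cX})=F(\cX).$
\end{proposition}
\begin{proof}
Write $\prf X_0=\langle\dA,\dB\rangle,$ and define $\dA_{\cX}$ in the same way as $\dB_{\cX}.$ The complex of morphisms from an object of $\dB_{\cX}$ to an object of $\dA_{\cX}$ is perfect over $R$ and has zero derived fibre. So it is acyclic.

We prove by induction on the length of $R$ that $\prf\cX=\langle\dA_{\cX},\dB_{\cX}\rangle.$ Let $R\to R'$ be a surjection with one-dimensional kernel, and let $\cX'$ be the induced deformation. Then $R$ is the homotopy fibre product $R'\times_{\Lambda}\CC,$ where $\Lambda=\CC\oplus\CC[1]$ is the trivial square-zero extension. By gluing of perfect complexes along such squares \cite[\S16.2]{Lu}, we have
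\[
\prf\cX\cong\prf\cX'\times_{\prf X_0\otimes\Lambda}\prf X_0.
\]
All three categories on the right have semiorthogonal decompositions whose components are defined by restriction to $X_0.$ For the first one this is the induction hypothesis, and for the middle one it is the decomposition $\langle\dA\otimes\Lambda,\dB\otimes\Lambda\rangle.$ Both functors preserve the components. Hence they commute with the decomposition triangles, and these triangles glue.

Now let $R\to R''$ be any map of Artinian rings, and let $\cX''$ be the induced deformation. The functors $\dA_{\cX}\otimes_RR''\to\dA_{\cX''}$ and $\dB_{\cX}\otimes_RR''\to\dB_{\cX''}$ are fully faithful. Their images together generate $\prf\cX''.$ So both are equivalences. In particular, $\dB_{\cX}\otimes_R\CC\cong\dB.$

The projection of a classical generator of $\prf\cX$ generates $\dB_{\cX}.$ Its DG algebra of endomorphisms $\dE$ is perfect over $R,$ and $\dE_0=\dE\otimes^{\mathbf L}_R\CC$ is smooth. For any $\dE$-bimodule $M$ over $R,$ a composition series of $R$ gives a finite functorial filtration of the derived complex of bimodule morphisms from $\dE$ to $M.$ Each of its factors is the derived complex of $\dE_0$-bimodule morphisms from $\dE_0$ to $M\otimes^{\mathbf L}_R\CC.$ These factors commute with direct sums in $M.$ Hence the diagonal bimodule is compact, and $\dE$ is smooth over $R.$

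It remains to compare the periods. By Proposition \ref{descent} and Lemma \ref{cohom}(1), we have $\HP_{-1}(\dB)=\HP_{-1}(X_0)=H^3(X_0,\CC).$ The module $\HC_{-1}(\dB_{\cX}/R)$ is a direct summand of $\HC_{-1}(\cX/R).$ So, by (\ref{cyclic}), the period $F(\dB_{\cX})$ is the kernel of the map
\[
H^3(X_0,\CC)\otimes R\lto\bH^3(\cX,\mathbf L\Omega^{\le1}_{\cX/R}).
\]
Since $X_0$ is a reduced local complete intersection, the cotangent complex of $\cX$ over $R$ is the sheaf $\Omega^1_{\cX/R}.$ Thus this kernel is (\ref{FX}).
\end{proof}

\begin{theorem}\label{main}
Let $C$ be a smooth connected projective complex curve of genus $g\ge1.$ There is a smooth and proper DG category $\dB,$ stably equivalent to $\prf C,$ with the following property. For every Artinian ring $R$ and every deformation of the principally polarized Jacobian $J(C)$ over $R,$ with period $F\subset H^1(C,\CC)\otimes R,$ there is a geometric deformation $\dB_R$ of $\dB$ such that $F(\dB_R)=F.$

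These deformations can be chosen compatibly with change of $R.$ In other words, $\dB$ has a formal deformation over a power series ring in $g(g+1)/2$ variables whose period map is an isomorphism onto the formal neighbourhood of $J(C)$ in $\fH_g.$
\end{theorem}
\begin{proof}
By Theorem \ref{submersion}, the map $\Per$ has a holomorphic section near $F_0$ that sends $F_0$ to the origin of $S.$ Compose it with the $R$-point $F,$ and let $\cX$ be the pullback of the Kuranishi family. Then $F(\cX)=F.$ By Proposition \ref{lifting}, the categories $\dB_R=\dB_{\cX}$ have all the required properties.
\end{proof}

\begin{remark}\label{limits}
The threefolds $X_t$ need not be K\"ahler. Suppose that $p_j$ lies on a second secant as in Lemma \ref{choice}(1), disjoint from the other chosen lines. Its strict transform has normal bundle $\cO(-1)^2,$ so it deforms to a curve in $X_t.$ In $X$ it is homologous to $\ell_j.$ Hence the deformed curve has degree zero on all of $H^2(X_t,\ZZ)=H^2(X_0,\ZZ).$

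For this reason we cannot take the category of perfect complexes on $X_t$ and expect it to be smooth and proper. By \cite{TV}, this holds for a compact complex manifold only if the manifold is an algebraic space. Likewise, each $\dB_R$ has a generator, but we do not claim that one generator of $\dB$ lifts to all orders. Whether some algebraic family of smooth and proper DG categories, deforming a noncommutative curve, dominates the moduli space of principally polarized abelian varieties for every $g$ remains open.
\end{remark}

\begin{conclusion}
Every curve is stably equivalent to a noncommutative curve whose formal deformations have arbitrary periods. The Schottky relations are therefore not preserved by adding and removing exceptional objects, although the Jacobian itself is. The same deformations converge as a family of compact complex threefolds, and the intermediate Jacobians of these threefolds represent all isogeny classes of complex abelian varieties of dimension $g.$
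\end{conclusion}

\end{document}
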